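\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{definitionlemma}[definition]{Definition and Lemma}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{construction}[definition]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{Low-dimensional representations\\ of pure braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

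\begin{abstract}
A representation of a pure braid group can be pulled back to any larger number of strands. We show that in fixed dimension this accounts for everything: up to a character, an irreducible representation of dimension~$r$ over an algebraically closed field depends on at most $r-1+6\log_2 r$ strands. For a sphere with $n\geq 180$ marked points we determine the smallest irreducible representations of the pure mapping class group which depend on all the points. They have dimension $n-2$ and are of Lauricella's hypergeometric type. Among primitive, tensor indecomposable representations the same is true for every $n\geq 4$.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Many authors have asked how small a linear representation of a braid group or mapping class group can be, see for instance \cite{Fo,Sy,FH,Ko,Zh}. The model result is Formanek's theorem \cite{Fo}: for $m\geq 7$, the irreducible complex representations of the braid group~$B_m$ whose dimension lies between~$2$ and $m-1$ all come from the Burau representation.

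Our aim is to prove a theorem of this kind for the pure braid groups~$P_m$. At first sight there can be none, since $P_m$ maps onto a free group of rank two and so has irreducible representations of every dimension. These examples ignore most of the strands, however. The real question is on how many strands an irreducible representation of dimension~$r$ can depend. We are not aware of any earlier bound for general~$r$.

\medskip

It is convenient to treat the point at infinity like the strands. Let $I\subset S^2$ be a set of $n\geq 4$ points, and write
\begin{equation}
\Gamma=\Gamma_I\cong\pi_1(\mathcal M_{0,n})
\end{equation}
for the pure mapping class group, so that $P_{n-1}\cong\Gamma\times\Z$. Representations are finite-dimensional, over an algebraically closed field~$\Bbbk$ of any characteristic. For $a\in I$ let $U_a$ be the kernel of the forgetful map $\Gamma_I\to\Gamma_{I\setminus\{a\}}$. We call~$a$ \textsl{essential} for an irreducible representation~$\rho$ if $U_a$ does not act by scalars, and we put
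\begin{equation}
\ess(\rho)=\text{number of essential points of }\rho\,.
\end{equation}
Up to a character, $\rho$ is pulled back from the sphere on which only the essential points are marked (Lemma~\ref{lem:forget}).

The basic examples are the \textsl{hypergeometric representations}~$\rho_u$ on the first cohomology of $S^2\setminus I$ with coefficients in a rank one local system with local monodromies $u_a\neq 1$. They have dimension $n-2$, and all points are essential, see Section~\ref{sec:hyp}.

\medskip

Let us describe the three ingredients with which we bound $\ess(\rho)$.
\begin{itemize}
\item
\textsl{Growing a disc.} Enlarge a disc by one marked point at a time. Whenever the Dehn twist about the current disc fails to commute with the mapping classes of the next one, the representation needs one more dimension. The resulting sequences of operators are the ``ladders'' of Section~\ref{sec:ladders}.
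\item
\textsl{Scalar twists.} The growth comes to a halt when a twist acts as a scalar. We show that a scalar twist forces certain normal subgroups to commute (Lemma~\ref{lem:central}).
\item
\textsl{Doubling.} Each such commutation doubles the dimension, so one has to start a new disc only logarithmically often.
\end{itemize}
Together they lead to the following statement, which is proved as Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:intro}
Let~$\rho$ be an irreducible representation of~$\Gamma$ of dimension $r\geq 2$.
\begin{enumerate}
\item
One always has $\ess(\rho)\leq r-1+6\log_2 r$.
\item
If~$\rho$ is imprimitive or tensor decomposable, then $\ess(\rho)\leq \frac r2+12\log_2 r$.
\item
Otherwise $\ess(\rho)\leq r+2$. In the case of equality, $\rho$ is the product of a character and the pullback of a hypergeometric representation along a forgetful map.
\item
If $n\geq 180$ and all points are essential, then $r\geq n-2$, and $r=n-2$ holds precisely for the products of a character and a hypergeometric representation.
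\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item
The coefficients of~$r$ in parts (i) and (ii) are optimal. Part (iv) needs some lower bound on~$n$, as it fails for $n=8,9,12$. Examples are given at the end of Section~\ref{sec:main}. We have not determined the best threshold, nor the full list of exceptions below it.
\item
Factorisation through forgetful maps was known in special situations. Cohen and Suciu \cite{CoSu} describe the components through the trivial character of the first characteristic variety of~$P_m$ in terms of three or four strands. Cohen, Falk and Randell \cite{CFR} treat epimorphisms onto free groups, and Chen \cite{Ch} those between pure surface braid groups. In dimension two there is also the general structure theorem of Corlette and Simpson \cite{CoSi} for quasi-projective varieties.
\item
Over~$\mathbb C$ the $\rho_u$ describe the monodromy of Lauricella's functions~$F_D$ \cite{DM}. Terada \cite{Te} characterised these functions by their local behaviour along the boundary divisors. Theorem~\ref{thm:intro} makes no assumption on local monodromy.
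\item
Commuting generators and subgroups are also the main tool in \cite{Fo,FH,Ko}. There the standard generators are all conjugate, which is not so for pure braids. The alternating form that we use to count dimensions is taken from Kionke and Schesler \cite{KS}, who applied it to direct products of non-abelian groups in answer to a question of Ab\'ert \cite{Ab}.
\end{enumerate}
\end{remark}

The remaining sections are arranged in the following way. Section~\ref{sec:ladders} contains the linear algebra. Section~\ref{sec:mcg} recalls what we need about marked spheres and analyses central twists. Section~\ref{sec:hyp} reviews the hypergeometric representations and gives a criterion for recognising them. In Section~\ref{sec:main} we construct long ladders and deduce Theorem~\ref{thm:intro}.

\section{Ladders of operators}
\label{sec:ladders}

In this section we collect three ways in which commutation relations force a vector space to be large. Let~$V$ be a $\Bbbk$-vector space of dimension $r\geq1$, and write $[x,y]=xy-yx$ for $x,y\in\End(V)$.

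\begin{definition}
A \textsl{ladder of length~$k$} is a sequence $(t_1,y_1),\dots,(t_k,y_k)$ of pairs in $\End(V)$ such that
\begin{equation}
[t_i,y_i]\neq 0\quad\text{for all } i\,,\qquad [t_j,t_i]=0=[t_j,y_i]\quad\text{for all } i<j\,.
\end{equation}
\end{definition}

Any subsequence of a ladder is a ladder. The next proof adapts the argument of~\cite{KS}.

\begin{lemma}
\label{lem:ladder}
Let $Z\subset\End(V)$ be a commutative unital subalgebra which commutes with all members of a ladder of length~$k$. Then $k+\dim(Zv)\leq r$ for all $v\in V$. In particular $k\leq r-1$.
\end{lemma}

\begin{proof}
The dimension of $Zv$ is maximal on a dense open set. Hence we may assume that there is $\alpha\in V^*$ with $\alpha([t_i,y_i]v)\neq 0$ for all~$i$. Give $V\oplus V^*$ the non-degenerate alternating form $\langle(v_1,\alpha_1),(v_2,\alpha_2)\rangle=\alpha_1(v_2)-\alpha_2(v_1)$, and set $\Psi(x)=(xv,\alpha\circ x)$. Then
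\begin{equation}
\langle\Psi(x),\Psi(y)\rangle=\alpha([x,y]v)\,.
\end{equation}
So $\Psi(Z)$ and the $\Psi(t_i)$ span an isotropic subspace, whose dimension is at most~$r$. The vectors $\Psi(y_i)$ are orthogonal to $\Psi(Z)$, and their pairing with the $\Psi(t_j)$ is triangular with non-zero diagonal. The subspace therefore has dimension $k+\dim\Psi(Z)\geq k+\dim(Zv)$.
\end{proof}

Now let a group~$G$ act irreducibly on~$V$. The action is \textsl{imprimitive} if~$G$ permutes the summands of a decomposition of~$V$ into at least two non-zero subspaces. It is \textsl{tensor decomposable} if $V=W\otimes W'$ with both factors of dimension at least two, and every $g\in G$ acts as a product $g_W\otimes g_{W'}$.

We use Clifford's theorem \cite{Cl} in the following form. The restriction of~$V$ to a normal subgroup~$N$ is a direct sum of simple modules of one and the same dimension, which we denote by $d(N)$. If~$V$ is primitive and tensor indecomposable, then~$N$ acts either by scalars or irreducibly.

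\begin{lemma}
\label{lem:doubling}
Let $G\subset\GL(V)$ be irreducible, and let $A_i\subset H_i$ for $1\leq i\leq p$ be normal subgroups of~$G$. Suppose that~$A_i$ commutes with~$H_j$ for $j>i$, but not with~$H_i$. Then $r\geq 2^p$.
\end{lemma}

\begin{proof}
Put $L_i=H_i\cdots H_p$ and $L_{p+1}=1$, and let $W\subset V$ be a simple $L_i$-module. The group commutators of~$A_i$ with~$H_i$ generate a non-trivial normal subgroup of~$G$, which fixes no non-zero vector because~$V$ is irreducible. Hence some element of~$A_i$ acts on~$W$ as a non-scalar operator. This operator commutes with~$L_{i+1}$, so~$W$ is not simple over~$L_{i+1}$. It follows that $d(L_i)\geq 2\,d(L_{i+1})$.
\end{proof}

\begin{lemma}
\label{lem:weyl}
Let $x_i,y_i\in\GL(V)$ for $1\leq i\leq w$ satisfy $x_iy_i=\zeta_iy_ix_i$ with scalars $\zeta_i\neq1$, and suppose that operators with different indices commute. Then $r\geq 2^w$.
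\end{lemma}

\begin{proof}
Let~$v$ be a common eigenvector of the~$x_i$. The vectors $\prod_{i\in J}y_i\,v$, for $J\subset\{1,\dots,w\}$, are common eigenvectors with pairwise different lists of eigenvalues.
\end{proof}

\section{Mapping class groups of marked spheres}
\label{sec:mcg}

In this section we first recall standard facts about~$\Gamma$, for which we refer to \cite[Ch.\,1]{Bi} and \cite[Sect.\,1.3, 4.2 and Ch.\,9]{FM}. We then study which twists can commute in a quotient of~$\Gamma$.

\medskip

Discs in~$S^2$ are closed and have no marked points on their boundary. A \textsl{$Q$-disc} is a disc~$D$ with $D\cap I=Q$. We write $D^{\mathrm c}$ for the complementary disc, $T_D=T_{D^{\mathrm c}}$ for the Dehn twist about~$\partial D$, and $\Gamma(D)\subset\Gamma$ for the classes supported in~$D$. If $|Q|=2$ we call~$T_D$ a \textsl{pair twist}.

Any two $Q$-discs are related by an element of~$\Gamma$. The group $\Gamma(D)$ is generated by the pair twists of the discs inside~$D$, and it commutes with~$T_D$ and with $\Gamma(D^{\mathrm c})$. For $Q=I$ it is all of~$\Gamma$.

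For $a\in I$ there is a split exact sequence
\begin{equation}
\label{eq:birman}
1\longrightarrow U_a\longrightarrow\Gamma_I\longrightarrow\Gamma_{I\setminus\{a\}}\longrightarrow 1\,.
\end{equation}
Point pushing identifies $U_a$ with $\pi_1(S^2\setminus(I\setminus\{a\}),a)$, in such a way that conjugation by~$\Gamma$ is the natural action. We therefore speak of \textsl{loops at~$a$}; such a class is supported near the loop.

A \textsl{fan} at~$a$ is a system of arcs from~$a$ to all the other marked points which meet only in~$a$. The loop~$x_b$ which follows the arc to~$b$ and encircles~$b$ is the pair twist of a neighbourhood of that arc. The following properties will be used.
\begin{enumerate}[label=(G\arabic*)]
\item
The~$x_b$ generate~$U_a$, and their product in cyclic order is~$1$. The group~$\Gamma$ preserves the $U_a$-conjugacy class of each~$x_b$, so it fixes all characters of~$U_a$.
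\item
A product~$h$ of consecutive~$x_b$, $b\in Q$, is a loop around a $Q$-disc~$D$. One has $h=T_{D'}T_D^{-1}$, where $D'\supset D$ is a disc neighbourhood of the arcs leading to~$Q$. The twist~$T_D$ conjugates the~$x_b$ with $b\in Q$ by~$h^{\pm1}$ and fixes the others.
\item
For discs $D\subset D'$, the group $\Gamma(D')$ is generated by $\Gamma(D)$ and the loops in~$D'$ at the marked points of $D'\setminus D$.
\item
If~$D$ is a disc neighbourhood of the arcs leading to~$b$ and~$c$, then $\Gamma(D)$ is generated by $x_b$, $x_c$ and~$T_D$.
\end{enumerate}
For an $\{a,b,c\}$-disc~$D$ we denote the commutator subgroup of $\Gamma(D)$ by $C(D)$, and its normal closure in~$\Gamma$ by $K_{abc}$. By (G4), $C(D)$ is the commutator subgroup of $\langle x_b,x_c\rangle$. Hence $K_{abc}\subset U_a$.

\medskip

For the rest of the section, $\rho$ is a homomorphism from~$\Gamma$ to any group. The words ``commute'', ``abelian'' and ``central'' refer to the image of~$\rho$.

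\begin{definitionlemma}
\label{lem:moves}
Let~$D$ be a $Q$-disc, let $l\in I\setminus Q$, and let $D'\supset D$ be a $(Q\cup\{l\})$-disc. Then~$T_D$ commutes with $\Gamma(D')$ if and only if it commutes with~$U_l$. If it does not, we say that \textsl{$l$ moves~$Q$}.
\end{definitionlemma}

\begin{proof}
By van Kampen's theorem, $U_l$ is generated by loops in~$D'$ and loops outside~$D$. The latter commute with~$T_D$, which gives one implication. The other follows from (G3).
\end{proof}

As~$U_l$ is normal, the notion is independent of the choice of discs. Moreover, if~$l$ does not move~$Q$, then~$U_l$ commutes with the whole normal closure of~$T_D$.

\begin{lemma}
\label{lem:triples}
\begin{enumerate}
\item
The point~$c$ moves $\{a,b\}$ if and only if $\rho(K_{abc})\neq1$. This condition is symmetric in $a,b,c$.
\item
Let~$D$ be a $Q$-disc. If~$T_D$ commutes with~$U_l$ for all $l\notin Q$, or for all $l\in Q$, then it is central.
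\item
If the twist of an $\{a,b\}$-disc is central, then~$U_a$ and~$U_b$ commute.
\item
A homomorphism defined on $\Gamma(D)$ has abelian image if this holds for its restrictions to all $\Gamma(D')$, where $D'\subset D$ is a disc with three marked points.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from (G4), and part (ii) from (G3) applied to~$D$ or~$D^{\mathrm c}$.

In (iii) no point~$c$ moves $\{a,b\}$, so by (i) the point~$b$ moves no pair $\{a,c\}$. Thus~$U_b$ commutes with all generators of~$U_a$ in a fan.

For (iv), the proof of Lemma~\ref{lem:moves} carried out inside~$D$ shows that each pair twist commutes with all loops in~$D$ at the remaining points. By (G3) all pair twists are then central.
\end{proof}

The next lemma is the key step of the paper.

\begin{lemma}
\label{lem:central}
Suppose that the twist of a $Q$-disc is central. Let $a,a'\in Q$ and $l,l'\in I\setminus Q$ be four distinct points. Then $K_{all'}$ commutes with~$U_{a'}$, and $K_{aa'l}$ commutes with~$U_{l'}$.
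\end{lemma}

\begin{proof}
The two claims are exchanged by passing to the complement of~$Q$, so we prove the first.

Choose a fan at~$l$ whose arcs lead, in this order, to~$a'$, to the points of $Q\setminus\{a,a'\}$, to~$a$, to~$l'$, and then to the rest. Put $z=x_{a'}$, $x=x_a$, $y=x_{l'}$, and let~$h$ be the product of the~$x_b$ with $b\in Q\setminus\{a\}$. By (G2) we have $hx=T_{D'}T_D^{-1}$, where~$D$ is a $Q$-disc and $z\in\Gamma(D')$. Since~$T_D$ is central, $hx$ commutes with~$z$.

Conjugate this relation by powers of the twists of the two discs encircled by~$h$ and by~$xy$. Using (G2) again, we find that $hx^{(k)}$ commutes with $z^{(j)}$ for all $j,k\in\Z$, where
\begin{equation}
x^{(k)}=(xy)^kx(xy)^{-k}\,,\qquad z^{(j)}=h^jzh^{-j}\,.
\end{equation}
In other words, conjugation by $\rho(x^{(k)})$ sends $\rho(z^{(j)})$ to $\rho(z^{(j-1)})$, whatever the value of~$k$. Every element of the commutator subgroup of $\langle x,y\rangle=\langle x,xy\rangle$ is a word in the~$x^{(k)}$ with exponent sum zero. Hence it commutes with~$z$.

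Let~$E$ be a thin disc neighbourhood of the arcs to~$a$ and~$l'$. We have shown that $C(E)$ commutes with the pair twist of one arc from~$l$ to~$a'$ which crosses~$\partial E$ once. By the change of coordinates principle, any two such arcs are related by a pure mapping class preserving~$E$, and such a class normalises $C(E)$. So the statement holds for all these arcs. As~$l$ and~$l'$ play the same role, it also holds for all arcs from~$l'$ to~$a'$ which cross~$\partial E$ once.

Finally, choose a fan at~$a'$ whose arcs to $a,l,l'$ cross~$\partial E$ once and run parallel outside~$E$, and whose other arcs avoid~$E$. Then $C(E)$ commutes with the generators belonging to~$l$, to~$l'$ and to the points outside~$E$. By the relation in (G1) these generate~$U_{a'}$. Since~$U_{a'}$ is normal, it commutes with $K_{all'}$.
\end{proof}

\section{Hypergeometric representations}
\label{sec:hyp}

In this section we recall the representations~$\rho_u$. Up to duality and characters they are the specialisations of the reduced Gassner representation \cite{Ga,Abd}. We begin with the classical rigidity of Pochhammer's equation, cf.\ \cite{Ka,DR}, and include a proof valid over~$\Bbbk$. By a \textsl{pseudo-reflection} we mean an invertible operator~$s$ such that $s-\id$ has rank at most one.

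\begin{lemma}
\label{lem:pochhammer}
Let $\dim V=r\geq2$, and let $s_1,\dots,s_{r+1}$ be pseudo-reflections of~$V$ with $s_1\cdots s_{r+1}=\nu\cdot\id$. They act irreducibly if and only if $\nu\neq1$ and $\det s_i\neq\nu$ for all~$i$. In this case no~$s_i$ is scalar, and~$\nu$ together with the numbers $\det s_i$ determines the tuple up to conjugation.
\end{lemma}

\begin{proof}
Write $s_i=\id+\xi_i\varphi_i$ with $\xi_i\in V$ and $\varphi_i\in V^*$. These assemble into maps $\Xi\colon\Bbbk^{r+1}\to V$ and $\Phi\colon V\to\Bbbk^{r+1}$. Let $A=\Phi\Xi$, so that $A_{ij}=\varphi_i(\xi_j)$. Let~$A_+$ be the strictly upper triangular part of~$A$, and put $B=(1-A_+)^{-1}$. Expanding the product gives
\begin{equation}
\label{eq:product}
\Xi B\Phi=(\nu-1)\id\,.
\end{equation}
For an irreducible tuple, $\Xi$ is surjective and~$\Phi$ is injective. Then $\nu=1$ would embed~$V$ into the line $\ker\Xi$, which is impossible.

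So assume $\nu\neq1$. By \eqref{eq:product}, $\Xi$ is surjective and~$\Phi$ is injective. Furthermore, $BA$ acts as $\nu-1$ on the image of $B\Phi$ and as~$0$ on $\ker\Xi$. Hence $M=A-(\nu-1)(1-A_+)$ has rank one, say $M_{ij}=p_iq_j$. Its entries are
\begin{equation}
M_{ij}=\nu A_{ij}\quad(i<j)\,,\qquad M_{ii}=\det s_i-\nu\,,\qquad M_{ij}=A_{ij}\quad(i>j)\,.
\end{equation}
Suppose that $M_{ii}=0$, so that $\varphi_i(\xi_i)=\nu-1\neq0$. If $q_i=0$, the line $\Bbbk\xi_i$ is invariant. If $p_i=0$, the~$\xi_j$ with $j\neq i$ span a non-zero invariant subspace of $\ker\varphi_i$. In both cases the tuple is reducible.

Suppose instead that all $M_{ii}\neq0$. Then $A_{ij}\neq0$ for $i\neq j$, so no~$s_i$ is scalar. A non-zero invariant subspace contains some~$\xi_j$, hence all of them, and so equals~$V$. Rescaling the pairs $(\xi_j,\varphi_j)$ we can arrange $q_j=1$ and $p_i=\det s_i-\nu$. This fixes~$A$, and with it the action on $V\cong\Bbbk^{r+1}/\ker A$.
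\end{proof}

\begin{construction}
\label{con:hyp}
Let $u=(u_a)_{a\in I}$ with $u_a\in\Bbbk\setminus\{0,1\}$ and $\prod_au_a=1$. Fix a point $\infty\in I$. The pure braid group $P\cong\Gamma\times\Z$ of the other points acts on the free group~$F$ generated by loops~$g_a$ around them. Regard~$u$ as a character of~$F$. Then~$P$ acts on the $(n-2)$-dimensional space
\begin{equation}
H^1(F;\Bbbk_u)=\big\{f\colon F\to\Bbbk\;\big|\;f(gh)=f(g)+u(g)f(h)\big\}\big/\,\Bbbk\,(u-1)\,.
\end{equation}
With a suitable orientation of the~$g_a$, the twist of a disc encircled by a product~$h$ of consecutive generators replaces $f(g_a)$ by
\begin{equation}
f(hg_ah^{-1})=u(h)f(g_a)+(1-u_a)f(h)
\end{equation}
for~$a$ in the disc, and leaves the other values alone. From this one reads off:
\begin{enumerate}
\item
the twist around two points $a,b$ is a pseudo-reflection of determinant $u_au_b$;
\item
the twist around all points except~$l$ and~$\infty$ is $(u_lu_\infty)^{-1}$ times a pseudo-reflection of determinant $u_lu_\infty$;
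\item
the full twist, which generates the factor~$\Z$, is the scalar $u_\infty^{-1}$.
\end{enumerate}
After multiplication by a character of~$P$ the action descends to~$\Gamma$. The result, defined up to a character of~$\Gamma$, is the \textsl{hypergeometric representation}~$\rho_u$.
\end{construction}

Consider a fan at $l\neq\infty$. By (i) and (ii), each $\rho_u(x_b)$ is a multiple of a pseudo-reflection~$s_b$. The relation $h=T_{D'}T_D^{-1}$ of (G2) for $Q=I\setminus\{l,\infty\}$ also holds in~$P$. Together with (i)--(iii) it gives
\begin{equation}
\label{eq:hypdata}
\det s_b=u_lu_b\,,\qquad\prod_{b\neq l}s_b=u_l\cdot\id\,.
\end{equation}
By Lemma~\ref{lem:pochhammer}, $\rho_u$ is irreducible and all points are essential for it.

\begin{lemma}
\label{lem:recognise}
Let~$\rho$ be an $(n-2)$-dimensional representation of~$\Gamma$. Suppose that each~$U_l$ acts irreducibly and that each pair twist acts as a multiple of a pseudo-reflection. Then $\rho\cong\chi\otimes\rho_u$ for some character~$\chi$ and some~$u$.
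\end{lemma}

\begin{proof}
Take a fan at $l\neq\infty$ and write $\rho(x_b)=\lambda_bs_b$ with pseudo-reflections~$s_b$. Their product is a scalar~$\nu$. Put $u_l=\nu$ and $u_b=\nu^{-1}\det s_b$. Taking determinants gives $\prod_au_a=1$, and Lemma~\ref{lem:pochhammer} gives $u_a\neq1$.

By the same lemma and \eqref{eq:hypdata}, we may assume that $\rho=\varepsilon\cdot\rho_u$ on~$U_l$ for a character~$\varepsilon$ of~$U_l$. This character is $\Gamma$-invariant by (G1). Hence for each $g\in\Gamma$ the operator $\rho(g)^{-1}\rho_u(g)$ commutes with $\rho_u(U_l)$, and it is a scalar by Schur's lemma.
\end{proof}

\section{Essential points of irreducible representations}
\label{sec:main}

In this section we show that any set of essential points supports a ladder which is almost as long as the set is large. We apply this first to imprimitive and tensor decomposable representations. Then we treat the remaining ones, and we close with examples.

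\medskip

Let $\rho\colon\Gamma\to\GL(V)$ be irreducible of dimension $r\geq2$. Central elements of the image are scalars. We abbreviate
\begin{equation}
\delta=6\log_2r\,.
\end{equation}

\begin{lemma}
\label{lem:forget}
Let $J\subset I$ be the set of essential points.
\begin{enumerate}
\item
We have $|J|\geq4$, and~$\rho$ is the product of a character and the pullback of a representation of~$\Gamma_J$ for which all points are essential.
\item
For $a\in J$ the group $\rho(U_a)$ is non-abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that~$U_a$ acts by a character. By (G1) and the splitting of \eqref{eq:birman}, this character extends to~$\Gamma$. After dividing by it, $\rho$ factors through $\Gamma_{I\setminus\{a\}}$. The forgetful map sends each~$U_b$ onto the corresponding subgroup, so we can repeat the step. At least four points remain, because the pure mapping class group of three points is trivial.

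(ii) Some pair twist $x_b\in U_a$ is non-scalar. By Lemma~\ref{lem:triples}(ii) some point~$c$ moves $\{a,b\}$. Then by (G4) $x_b$ does not commute with~$x_c$.
\end{proof}

\begin{construction}
\label{con:greedy}
Let~$R$ be a set of essential points. We remove subsets $X_1,X_2,\dots$ from~$R$ in rounds. A point of~$R$ is \textsl{available} as long as it has not been removed. Round~$i$ runs as follows.
\begin{enumerate}
\item
Choose available points $a,a'$ whose pair twist is non-scalar, and put $Q=\{a,a'\}$. If there are no such points, the construction ends.
\item
As long as some available point moves~$Q$, add one such point to~$Q$. Call the final set~$Q_i$.
\item
Distinguish three cases.
\begin{enumerate}[label=(\alph*)]
\item
The twist of a $Q_i$-disc is non-scalar. Let~$A_i$ be its normal closure, and put $X_i=Q_i$.
\item
That twist is scalar, and no available point outside~$Q_i$ moves $\{a,a'\}$. Let~$A_i$ be the normal closure of the twist of an $\{a,a'\}$-disc, and put $X_i=Q_i$.
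\item
That twist is scalar, and an available point $l\notin Q_i$ moves $\{a,a'\}$. Put $A_i=K_{aa'l}$ and $X_i=Q_i\cup\{l\}$.
\end{enumerate}
\item
Let~$H_i$ be the product of the~$U_b$ with $b\in X_i$, and remove~$X_i$.
\end{enumerate}
\end{construction}

\begin{proposition}
\label{prop:long}
Let~$R$ be a set of essential points and~$D$ an $R$-disc. There are elements $t_j,y_j\in\Gamma(D)$ whose images form a ladder of length at least $|R|-\delta$. They can be chosen such that, for $i<j$ and $g\in\{t_i,y_i\}$, the classes~$t_j$ and~$g$ are supported in two disjoint discs.
\end{proposition}

\begin{proof}
Run Construction~\ref{con:greedy}. Choose pairwise disjoint $Q_i$-discs in~$D$, and within each of them nested discs for the successive sets~$Q$ of step (ii). Each enlargement $D_1\subset D_2$ provides a non-commuting pair $(T_{D_1},y)$ with $y\in\Gamma(D_2)$. Listed in order of appearance, these pairs form a ladder of length $k=\sum_i(|Q_i|-2)$. The claim about supports holds since~$T_{D_1}$ can be supported on either side of~$\partial D_1$.

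Call a round \textsl{special} if it falls under case (c) and~$A_i$ acts by scalars. Let~$w$ be the number of special rounds, $p$ the number of other rounds, and~$q$ the number of points available at the end. Then
\begin{equation}
\label{eq:count}
|R|\leq k+3w+3p+q\,.
\end{equation}
In a special round, the two generators in (G4) for an $\{a,a',l\}$-disc commute up to a scalar different from~$1$. These discs can be chosen disjoint, so $r\geq2^w$ by Lemma~\ref{lem:weyl}.

Now consider a round which is not special. We have $A_i\subset H_i$. The group~$A_i$ commutes with~$U_b$ for every point~$b$ which is still available afterwards: this holds by construction in cases (a) and (b), and by Lemma~\ref{lem:central} in case (c). On the other hand~$A_i$ does not commute with~$H_i$. In cases (a) and (b) this is Lemma~\ref{lem:triples}(ii). In case (c), Lemma~\ref{lem:central} shows that~$A_i$ commutes with~$U_b$ for all $b\in I\setminus X_i$, so it would otherwise be central.

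For the~$q$ points left at the end, the groups~$U_b$ are non-abelian by Lemma~\ref{lem:forget}(ii), and they commute with each other by Lemma~\ref{lem:triples}(iii). Append the pairs $(U_b,U_b)$ to the list of pairs $(A_i,H_i)$ from the non-special rounds. Lemma~\ref{lem:doubling} then gives $r\geq2^{p+q}$. By \eqref{eq:count} we conclude that $|R|\leq k+\delta$.
\end{proof}

\begin{proposition}
\label{prop:half}
If~$\rho$ is imprimitive or tensor decomposable, then $\ess(\rho)\leq\frac r2+2\delta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:forget} we may assume that all~$n$ points are essential. Note that $\delta\geq6$.

\textsl{Tensor products:}
Let $V=W\otimes W'$. For commuting $g,h\in\Gamma$ we have $g_Wh_W=\omega(g,h)\,h_Wg_W$ with a scalar $\omega(g,h)$, and the inverse scalar appears on~$W'$. On a pair of commuting subgroups, $\omega$ is multiplicative in each variable.

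Suppose first that $\omega=1$ for any two pair twists of disjoint discs. Then $\omega=1$ for any two classes supported in disjoint discs. Take the ladder of Proposition~\ref{prop:long} for $R=I$. Each of its pairs fails to commute on~$W$ or on~$W'$, so it splits into a ladder on~$W$ and a ladder on~$W'$. By Lemma~\ref{lem:ladder},
\begin{equation}
n-\delta\leq\dim W+\dim W'-2\leq\tfrac r2\,.
\end{equation}

Otherwise there are pair twists $g,h$ of disjoint discs with $\zeta=\omega(g,h)\neq1$. Let~$D$ be a disc which is disjoint from both and contains the other $n-4$ points. Conjugation by $S=g_W\otimes\id$ multiplies $\rho(h)$ by~$\zeta$, and it multiplies each element of $\rho(\Gamma(D))$ by a scalar. So~$S$ permutes the generalised eigenspaces of $\rho(h)$ and fixes none of them. Let~$V'$ be the sum of one such space from each orbit. It is $\Gamma(D)$-invariant and has dimension at most~$\frac r2$. Two elements of $\Gamma(D)$ which commute on~$V'$ commute on all $S^jV'$, and hence on~$V$. The ladder in $\Gamma(D)$ therefore restricts to a ladder on~$V'$, which gives $n-4-\delta\leq\frac r2-1$.

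\textsl{Imprimitive representations:}
Let~$\Gamma$ permute~$N\geq2$ summands of~$V$, each of dimension $r/N$. By merging summands we may assume that the induced permutation group~$G$ is primitive.

Suppose that~$G$ is abelian. Then it has prime order, and some pair twist~$T_D$ generates it. Here we let~$D$ be the side with $n-2$ points. Multiply each member of the ladder in $\Gamma(D)$ by a power of~$T_D$ so that it preserves all summands. The result is again a ladder. It commutes with~$T_D$, so it restricts to a ladder on a single summand. Thus $n-2-\delta\leq\frac r2-1$.

Suppose now that~$G$ is non-abelian. Being primitive, it has trivial centre. Let~$R$ be the set of points~$a$ for which~$U_a$ maps trivially to~$G$, and let~$D$ be an $R$-disc. Then $\Gamma(D)$ preserves every summand, while by (G3) the group $\Gamma(D^{\mathrm c})$ permutes them transitively. So the ladder in $\Gamma(D)$ restricts to a single summand, and
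\begin{equation}
\label{eq:inR}
|R|-\delta\leq\tfrac rN-1\,.
\end{equation}
To bound the other points, choose a non-trivial irreducible constituent~$\sigma$ of the complex permutation representation of~$G$. It is faithful, because non-trivial normal subgroups of~$G$ are transitive. Since~$G$ has trivial centre, all points outside~$R$ are essential for~$\sigma$. As $\dim\sigma\leq r$, Proposition~\ref{prop:long} applied to~$\sigma$ gives a ladder $(t_j,y_j)$ in~$G$ of length $k\geq n-|R|-\delta$.

No~$t_i$ lies in $\langle t_{i+1},\dots,t_k\rangle$, as this subgroup commutes with~$y_i$. So the order of the abelian group $\langle t_1,\dots,t_k\rangle$ has at least~$k$ prime factors, counted with multiplicity. This order divides the product of the orbit lengths, and a number~$o$ has at most $o/2$ prime factors. Hence $k\leq N/2$. Adding \eqref{eq:inR} and using $2\leq N\leq r$, we obtain
\begin{equation}
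n\leq\tfrac N2+\tfrac rN-1+2\delta\leq\tfrac r2+2\delta\,.\qedhere
\end{equation}
\end{proof}

By Clifford's theorem, the representations not covered by Proposition~\ref{prop:half} satisfy the following condition.
\begin{itemize}
\item[(C)]
Every normal subgroup of~$\Gamma$ acts either by scalars or irreducibly.
\end{itemize}

\begin{lemma}
\label{lem:generic}
Assume (C) and that all points are essential. Then every $Q\subset I$ with $2\leq|Q|\leq n-2$ is moved by every $l\in I\setminus Q$. Consequently $r\geq n-2$.
\end{lemma}

\begin{proof}
All~$U_l$ act irreducibly. So a set~$Q$ with non-scalar twist is moved by every point outside it, and we have to exclude scalar twists.

At least one pair twist is non-scalar. By Lemma~\ref{lem:triples}(i) the same is then true for every pair which meets this pair, and hence for all pairs.

Next we show that no $K_{abl}$ acts by scalars. Suppose that it does, and let~$T$ be the twist of an $\{a,b\}$-disc. Apply Lemma~\ref{lem:triples}(i) to the projectivisation of~$\rho$. This gives $\rho(TxT^{-1})=\varepsilon(x)\rho(x)$ for all $x\in U_l$, with a character~$\varepsilon$ of~$U_l$. By (G1) every conjugate of~$T$ yields the same character, so by Schur's lemma it acts as a multiple of $\rho(T)$. The normal closure of~$T$ is then abelian and non-scalar, contradicting (C).

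If the twist of a $Q$-disc were scalar, Lemma~\ref{lem:central} would make some $K_{aa'l}$ commute with some~$U_{l'}$. It would then act by scalars, which we have just excluded.

Nested discs with $2,3,\dots,n-1$ points now provide a ladder of length $n-3$, and Lemma~\ref{lem:ladder} gives $r\geq n-2$.
\end{proof}

\begin{lemma}
\label{lem:equality}
If $r=n-2$ in Lemma~\ref{lem:generic}, then every pair twist acts as a multiple of a pseudo-reflection.
\end{lemma}

\begin{proof}
This is clear for $r=2$, so let $r\geq3$. Write the given operator as $t=\rho(T_D)$, where~$D$ contains~$r$ marked points. We make two observations.
\begin{enumerate}[label=(\arabic*)]
\item
A commutative unital algebra~$Z$ which commutes with $\rho(\Gamma(D))$ satisfies $\dim(Zv)\leq2$ for all~$v$.
\item
Let $D_0\subset D$ be a disc with $m\geq2$ marked points. A ladder in the algebra generated by~$t$ and $\rho(\Gamma(D_0))$ has length at most $m-2$.
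\end{enumerate}
For (1), note that $\Gamma(D)$ contains a ladder of length $r-2$ by Lemma~\ref{lem:generic}, and apply Lemma~\ref{lem:ladder}. For (2), enlarge~$D_0$ point by point to~$D$, and then once more. This prolongs any such ladder by $r-m+1$ pairs, and the total length is at most $r-1$.

By (1), the minimal polynomial of the non-scalar operator~$t$ has degree two. We claim that it has a root~$\lambda$ with the following property: if $e=t-\lambda$, then $\Gamma(D)$ acts on $eV$ through an abelian group. By Lemma~\ref{lem:triples}(iv) it suffices to check this for three-point discs in~$D$.

\textsl{One root:}
Here $e^2=0$. Let $x,y$ be the images of the two generators in (G4) for a three-point disc in~$D$. If $e[x,y]\neq0$, then $(x,ey),(ex,y)$ is a ladder of length two, contrary to (2). So~$x$ and~$y$ commute on~$eV$.

\textsl{Two roots:}
Here $V=V_1\oplus V_2$ is the sum of two eigenspaces, and both projections are polynomials in~$t$. Ladders on~$V_1$ and on~$V_2$ can thus be concatenated. By (2) and Lemma~\ref{lem:generic}, the group of a three-point disc in~$D$ is non-abelian on exactly one~$V_i$. Call~$i$ the \textsl{colour} of the triple. It does not depend on the disc, since any two choices are related by $\Gamma(D)$.

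Suppose that both colours occur. Then both occur among the triples of some four points $a,b,c,d$. After renaming, $\{a,b,c\}$ and $\{a,d,c\}$ have colour~$1$, and $\{b,a,d\}$ has colour~$2$. Join $a,b,c,d$ in this cyclic order by arcs in~$D$ which bound a quadrilateral without further marked points. Denote the pair twists of its sides by $T_{ab},T_{bc},T_{cd},T_{da}$. Then
\begin{equation}
(T_{ab},T_{bc})\,,\quad(T_{da},T_{cd})
\end{equation}
is a ladder on~$V_1$. Indeed, $T_{da}$ commutes with~$T_{ab}$ on~$V_1$ because $\{b,a,d\}$ has colour~$2$, and it commutes with~$T_{bc}$ because the arcs are disjoint. Together with the pair $(T_{da},T_{ab})$ on~$V_2$ we get a ladder of length three for a four-point disc, contrary to (2). So all triples have the same colour, and the corresponding eigenvalue~$\lambda$ proves the claim.

\textsl{The rank of~$e$:}
Let $x\in\rho(\Gamma(D))$. By the claim, $ex$ commutes with $\rho(\Gamma(D))$. If~$x$ were non-scalar on~$eV$, then $v,ev,xev$ would be linearly independent for generic~$v$, as $eV\neq V$. This contradicts (1) for the algebra generated by~$e$ and~$ex$. Hence~$x$ acts by a scalar on~$eV$, and by the same scalar on $V/\ker e\cong eV$.

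Consequently every operator which vanishes on $\ker e$ and has image in~$eV$ commutes with $\rho(\Gamma(D))$. If $e^2=0$, let~$Z$ be spanned by all these operators and the identity. If there are two roots, take only the identity and those operators which are diagonal in a fixed basis of~$eV$. In both cases~$Z$ is a commutative algebra, and $Zv=\Bbbk v\oplus eV$ for generic~$v$. By (1), $e$ has rank one.
\end{proof}

Putting the pieces together, we arrive at our main result.

\begin{theorem}
\label{thm:main}
Statements (i)--(iv) of Theorem~\ref{thm:intro} hold over every algebraically closed field.
\end{theorem}

\begin{proof}
Part (i) follows from Proposition~\ref{prop:long} and Lemma~\ref{lem:ladder}. Part (ii) is Proposition~\ref{prop:half}. For part (iii), pass to the essential points by Lemma~\ref{lem:forget}, and apply Lemmas~\ref{lem:generic}, \ref{lem:equality} and~\ref{lem:recognise}.

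For part (iv), suppose that all points are essential and $r\leq n-2$. If~$\rho$ were imprimitive or tensor decomposable, part (ii) would give
\begin{equation}
\tfrac n2+1\leq12\log_2(n-2)\,.
\end{equation}
For $n=180$ the left-hand side is~$91$ and the right-hand side is less than~$90$, and from there on the left-hand side grows faster. So part (iii) applies. Conversely, we saw in Section~\ref{sec:hyp} that each $\chi\otimes\rho_u$ is irreducible of dimension $n-2$ with all points essential.
\end{proof}

\begin{remark}
\begin{enumerate}
\item
Up to a character, an irreducible representation of~$P_m$ is a representation of~$\Gamma_I$, where~$I$ consists of the~$m$ strands and~$\infty$. So in dimension~$r$ it is the product of a character and a representation pulled back from at most $r-1+6\log_2r$ strands. If $m\geq180$ and no strand can be forgotten in this way, then $r\geq m-2$.
\item
Let~$G$ be a non-abelian simple quotient of~$\Gamma$, and assume that the quotient map does not factor through any forgetful map. A non-trivial irreducible representation of~$G$ satisfies (C), and all points are essential for it. By Lemma~\ref{lem:generic} its dimension is at least $n-2$, for all $n\geq4$ and in every characteristic.
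\end{enumerate}
\end{remark}

\medskip
\noindent
\textbf{\textsl{Tensor products on disjoint sets of points}: }
Split~$I$ into subsets $J_1,\dots,J_k$ with at least four elements each. Pull back a hypergeometric representation from each~$\Gamma_{J_i}$ and form the tensor product. For a suitable $a\in J_i$, the group~$U_a$ acts irreducibly on the $i$-th factor and trivially on the others. The product is therefore irreducible of dimension $\prod_i(|J_i|-2)$, and all points are essential. Some of the resulting values are as follows.
\begin{center}
\begin{tabular}{c|ccccc}
sizes $|J_i|$ & $(m)$ & $(4,m)$ & $(4,4)$ & $(4,5)$ & $(4,4,4)$\\
\hline
$r$ & $m-2$ & $2m-4$ & $4$ & $6$ & $8$\\
$\ess(\rho)$ & $r+2$ & $\frac r2+6$ & $8$ & $9$ & $12$
\end{tabular}
\end{center}
The first two columns show that the coefficients of~$r$ in Theorem~\ref{thm:intro}(i) and (ii) cannot be lowered. The last three have $r<n-2$, so part (iv) does not extend to all $n\geq4$.

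\begin{thebibliography}{CoSu}

\bibitem[Ab]{Ab}
M.~Ab\'ert, \textsl{Representing graphs by the non-commuting relation}, Publ. Math. Debrecen \textbf{69} (2006).

\bibitem[Abd]{Abd}
M.\,N.~Abdulrahim, \textsl{Complex specializations of the reduced Gassner representation of the pure braid group}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem[Bi]{Bi}
J.\,S.~Birman, \textsl{Braids, links, and mapping class groups}, Ann. of Math. Studies \textbf{82}, Princeton University Press, 1974.

\bibitem[CFR]{CFR}
D.\,C.~Cohen, M.~Falk and R.~Randell, \textsl{Pure braid groups are not residually free}, in: Configuration spaces, Edizioni della Normale, 2012.

\bibitem[Ch]{Ch}
L.~Chen, \textsl{Surjective homomorphisms between surface braid groups}, Israel J. Math. \textbf{232} (2019).

\bibitem[Cl]{Cl}
A.\,H.~Clifford, \textsl{Representations induced in an invariant subgroup}, Ann. of Math. \textbf{38} (1937).

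\bibitem[CoSi]{CoSi}
K.~Corlette and C.~Simpson, \textsl{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008).

\bibitem[CoSu]{CoSu}
D.\,C.~Cohen and A.\,I.~Suciu, \textsl{Characteristic varieties of arrangements}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999).

\bibitem[DM]{DM}
P.~Deligne and G.\,D.~Mostow, \textsl{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem[DR]{DR}
M.~Dettweiler and S.~Reiter, \textsl{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. \textbf{30} (2000).

\bibitem[FH]{FH}
J.~Franks and M.~Handel, \textsl{Triviality of some representations of $\mathrm{MCG}(S_g)$ in $\GL(n,\mathbb C)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. \textbf{141} (2013).

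\bibitem[FM]{FM}
B.~Farb and D.~Margalit, \textsl{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fo]{Fo}
E.~Formanek, \textsl{Braid group representations of low degree}, Proc. London Math. Soc. \textbf{73} (1996).

\bibitem[Ga]{Ga}
B.\,J.~Gassner, \textsl{On braid groups}, Abh. Math. Sem. Univ. Hamburg \textbf{25} (1961).

\bibitem[Ka]{Ka}
N.\,M.~Katz, \textsl{Rigid local systems}, Ann. of Math. Studies \textbf{139}, Princeton University Press, 1996.

\bibitem[Ko]{Ko}
M.~Korkmaz, \textsl{Low-dimensional linear representations of mapping class groups}, J. Topol. \textbf{16} (2023).

\bibitem[KS]{KS}
S.~Kionke and E.~Schesler, \textsl{On representations of direct products and the bounded generation property of branch groups}, Arch. Math. \textbf{120} (2023).

\bibitem[Sy]{Sy}
I.~Sysoeva, \textsl{Dimension $n$ representations of the braid group on $n$ strings}, J. Algebra \textbf{243} (2001).

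\bibitem[Te]{Te}
T.~Terada, \textsl{Probl\`eme de Riemann et fonctions automorphes provenant des fonctions hyperg\'eom\'etriques de plusieurs variables}, J. Math. Kyoto Univ. \textbf{13} (1973).

\bibitem[Zh]{Zh}
X.~Zhong, \textsl{Rigidity of the period map up to finite covers}, arXiv:2608.29351.

\end{thebibliography}

\end{document}
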